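\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\mc}{\mathcal{C}}
\newcommand{\md}{\mathcal{D}}
\newcommand{\ep}{\epsilon}

\begin{document}
\title{A mixing Newtonian gas in dimensions two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We add to the hard sphere interaction a repulsive pair potential, supported on a set of arbitrarily small volume and surface area, for which the equilibrium dynamics of the infinite gas is mixing of all orders. This holds in every dimension $d\ge2$, at every temperature and at every activity below a fixed threshold.
\end{abstract}

\maketitle

\section{Introduction}
A classical gas is an infinite collection of particles, with positions $q_i\in\rr^d$ and velocities $v_i\in\rr^d$, that moves according to the formal Hamiltonian
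\[
H=\frac12\sum_i|v_i|^2+\sum_{i<j}V(q_i-q_j).
\]
For a large class of pair potentials $V$, the motion defines a flow $\Phi_t$ that preserves the Gibbs measure $\mu$ \cite{Si74, La, Al}. The gas is called mixing if
\[
\lim_{t\to\infty}\mu(A\cdot B\circ\Phi_t)=\mu(A)\mu(B)
\]
for all bounded observables $A$ and $B$. Equivalently, every initial state with a density with respect to $\mu$ returns to equilibrium.

Whether an interacting gas can have this property is an old question \cite{LP, La}. Mixing and stronger properties were proved in the 1970s for the ideal gas \cite{VS}, hard rods on the line \cite{Si72, AGL}, harmonic crystals \cite{LL} and independent particles in a periodic field \cite{GL}. All of these reduce to systems without interaction. For a survey, see \cite{BGST}. Finitely many hard spheres on a torus are ergodic once the conserved quantities are fixed \cite{Sim}, but no estimate uniform in their number is available. The derivation of the Boltzmann equation for long times \cite{DHM} concerns a limit in which the volume fraction tends to zero. We know of no earlier example of a mixing gas with a nonzero pair interaction in dimension $d\ge2$.

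One way around the difficulty is to add noise to the velocities, as in the work of Olla, Varadhan and Yau \cite{OVY}, Fritz, Funaki and Lebowitz \cite{FFL} and Liverani and Olla \cite{LO}. In this article the dynamics stays Hamiltonian, translation invariant and at fixed density. The freedom that we use is the choice of $V$. We surround a hard sphere by a sparse `halo' of very small repulsive bumps, and obtain the following results.
\begin{itemize}
\item We construct the infinite dynamics for every halo of small total surface area.
\item We find arbitrarily small halos for which the gas is mixing of all orders. One halo serves for all temperatures and all small activities.
\end{itemize}
The precise statements are in Section \ref{results}.

The halo is built in stages, in the spirit of Anosov and Katok \cite{AK}. Each stage imitates random collisions for a long but finite time, by Gallavotti's argument for the Lorentz gas \cite{Ga}. Such an imitation readily gives information along a sequence of times. Mixing concerns all times, including those at which one stage has stopped looking random. The main point of the proof is an estimate for the next stage that does not depend on the fine structure of the earlier ones. It is of the type studied by Katznelson and Tzafriri \cite{KT}, and we derive it from time reversal.

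We do not know whether hard spheres without a halo are mixing. That problem is not settled here.

\section{Set-up and statements of main results}\label{results}
Fix $d\ge2$, and let $B_\rho$ be the ball of radius $\rho$ about the origin. A {\it bump} is a triple $(c,r,h)$ with $c\in\rr^d$, $0<r\le1$ and $0<h<\infty$. A {\it halo} $W$ is a family of bumps with finitely many centers in each bounded set. We use the same letter for the even function
\[
W(x):=\sum_{(c,r,h)\in W}h\bigl(1_{\{|x-c|\le r\}}+1_{\{|x+c|\le r\}}\bigr).
\]
The {\it size} of the halo is $s(W):=\sum r^{d-1}$. The pair potential is $V(x)=\infty$ for $|x|<1$ and $V(x)=W(x)$ otherwise. Let $K(W)$ be the union of the closed unit ball and the support of $W$. The {\it range} of $W$ is $\sup\{|x|:x\in K(W)\}$.

Particles have unit mass. They move freely until some $q_i-q_j$ reaches one of the spheres across which $V$ jumps. The two particles then receive opposite impulses normal to that sphere, with conservation of energy. They pass through if they have enough energy, and are reflected otherwise. We call both outcomes an {\it impact}.

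For finitely many particles, almost every trajectory is defined for all time. Its impacts do not accumulate, and each is transversal and involves one pair and one sphere. The flow preserves Lebesgue measure. This is the usual argument for billiards \cite[Chapter 6]{CFS}: the map from one impact to the next preserves the flux measure, and Poincar\'e recurrence excludes accumulation.

Let $\varphi$ be the centered Gaussian density on $\rr^d$ with covariance $\beta^{-1}I$. A Gibbs measure with activity $z$ and inverse temperature $\beta$ is a law on locally finite configurations $\omega$ with the following property. Given the particles outside a bounded region, the law inside has density proportional to $e^{-\beta U}$ with respect to the Poisson process of intensity $z\,dq\,\varphi(v)dv$. Here $U$ is the potential energy of the pairs that meet the region.

The first theorem constructs the dynamics. A halo will be called {\it admissible} if $s(W)\le s_0$.

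\begin{thm}\label{dyn}
There are $s_0,z_0\in(0,1]$, depending only on $d$, such that the following holds for every admissible halo $W$, every $z\in(0,z_0]$ and every $\beta>0$. There is a unique Gibbs measure $\mu_W$. There is $\tau>0$ such that, for $\mu_W$-almost every $\omega$ and every $\rho$, the motion started from $\omega\cap B_R$, observed in $B_\rho$ during $[-\tau,\tau]$, is the same for all large $R$. The limiting motion extends to a flow $(\Phi_t)_{t\in\rr}$ that preserves $\mu_W$.
\end{thm}

The next theorem is our main result.

\begin{thm}\label{main}
Take any $\ep>0$ and any locally bounded measurable $g:\rr^d\to[0,\infty)$. There is an admissible halo $W$ with
\[
s(W)\le\ep,\qquad W=0\text{ on }B_{1/\ep},\qquad \int g(x)W(x)\,dx\le\ep
\]
that has the following property. For every $z\in(0,z_0]$, $\beta>0$, $k\ge1$ and all bounded measurable $A_0,\ldots,A_k$,
\[
\mu_W\Bigl(\prod_{i=0}^kA_i\circ\Phi_{t_i}\Bigr)\longrightarrow\prod_{i=0}^k\mu_W(A_i)\quad\text{as }\min_i(t_{i+1}-t_i)\to\infty.
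\]
\end{thm}

A particle meets the halos of the others at a mean rate of order $z\ep$. For small $\ep$, nearly all of its impacts are therefore ordinary hard sphere collisions.

Theorem \ref{main} has some limitations. The halo is not rotation invariant. It is finite everywhere, but the heights of the bumps tend to infinity as their radii tend to zero. We also obtain no rate of mixing.

Section \ref{prelim} contains the lemmas on which the proofs rest. We prove Theorem \ref{dyn} in Section \ref{dynproof} and Theorem \ref{main} in Section \ref{mainproof}.

\section{Preliminary lemmas}\label{prelim}
The letters $C$ and $c$ denote positive constants that depend only on $d$, $z$ and $\beta$, and on any subscripts shown. These and all other constants can be chosen uniformly for $(z,\beta)$ in a compact subset of $(0,z_0]\times(0,\infty)$. Halos are admissible unless otherwise stated.

The hard core implies that a ball of radius $\rho\ge1$ contains at most $C\rho^d$ particles. We may thus choose $s_0$ so small that the halos of all particles of any configuration cover at most a quarter of any such ball.

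If $W$ has range less than $L/4$, let $\mu_{W,L}$ be the Gibbs measure on the torus of side $L$. Write $U(x|\omega):=\sum_{q\in\omega}V(x-q)$. Every Gibbs measure $\mu$ satisfies
\begin{equation}\label{gnz}
\mu\Bigl(\sum_iF(q_i,v_i,\omega\setminus i)\Bigr)=z\iint\mu\bigl(F(x,v,\omega)e^{-\beta U(x|\omega)}\bigr)\varphi(v)\,dx\,dv.
\end{equation}
Since $V\ge0$, its $n$-point correlation function is at most $z^ne^{-\beta U}\prod\varphi(v_i)$, where $U$ is the potential energy of the $n$ points.

On a torus, stationarity shows that the mean rate of impacts is the integral of the normal relative speed against the Gibbs density on the spheres. So the mean number of pairs per unit volume that meet a given family of bumps of size $\delta$ during a unit of time is at most $C\delta$. We call this the {\it flux bound}.

A family of halos is {\it tight} if the size of the bumps with $|c|>D$ tends to zero as $D\to\infty$, uniformly over the family. Examples are the halos with a common bound on the range, and the subfamilies of one halo.

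\begin{lmm}\label{gibbs}
If $z_0$ is small enough, the Gibbs measure $\mu_W$ is unique, translation invariant and tail trivial. Moreover:
\begin{enumerate}
\item[(a)] If $W'\subseteq W$, the two Gibbs measures, on $\rr^d$ or on a torus, have a translation invariant coupling in which the symmetric difference has density at most $C|\{W\ne W'\}|$.
\item[(b)] The total variation distance between the restrictions of $\mu_W$ and $\mu_{W,L}$ to $B_\rho$ tends to zero as $L\to\infty$, uniformly over the members of a tight family that have range less than $L/4$.
\end{enumerate}
\end{lmm}
\begin{proof}
Take $z_0$ such that $z_0|K(W)|\le1/3$ for all admissible $W$. Uniqueness is then classical \cite[Chapter 4]{Ru}, and it implies translation invariance and tail triviality.

For the rest we use the construction of \cite{FFG}. Let points be born at rate $z\,dq$ and live for independent exponential times of mean one. The parents of a point are the points alive at its birth whose positions differ from its own by an element of $K(W)$. Keep a point with probability $e^{-\beta U}$, where $U$ is its interaction with its kept parents. If each point has finitely many ancestors, this rule is well defined, and the kept points alive at time zero have the Gibbs law.

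Lines of ancestors with successive displacements $x_1,\ldots,x_j$ have mean density $\prod_iz1_{K(W)}(x_i)$, of total mass at most $3^{-j}$. Thus the set of ancestors is finite. If we use the same randomness for $W'$, the fate of a point changes only if one of its lines has a displacement in $\{W\ne W'\}$. This gives (a). For a tight family, all ancestors of the points in $B_\rho$ lie in a fixed large ball with probability close to one. This gives (b).
\end{proof}

We next define a {\it noisy system}. It is specified by a finite halo $W$ and numbers $0<\theta,\theta'\le1$, $3\le\ell\le\ell'$ and $L\ge10\ell'$, with the range of $W$ at most $\ell$. Let $\ma_\ell:=\{x:\ell<|x|<2\ell\}$. Particles move on the torus of side $L$ as before. In addition, a pair with $x=q_i-q_j$ and $w=v_i-v_j$ makes the {\it random collision}
\[
v_i\mapsto v_i-(w\cdot\sigma)\sigma,\qquad v_j\mapsto v_j+(w\cdot\sigma)\sigma,\qquad\sigma\in S^{d-1},
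\]
at rate $\gamma(x)(w\cdot\sigma)_-\,d\sigma$, where
\[
\gamma:=\frac{\theta}{|\ma_\ell|}1_{\ma_\ell}+\frac{\theta'}{|\ma_{\ell'}|}1_{\ma_{\ell'}}.
\]
To realize this, give each pair of labels Poisson marks $(t,\sigma,u)$, $u>0$, with intensity $\theta|\ma_\ell|^{-1}dt\,d\sigma\,du$. A mark causes a collision if $x\in\ma_\ell$ and $u<(w\cdot\sigma)_-$. Marks of a second kind do the same for $(\theta',\ell')$.

The jump part of the generator is symmetric in $L^2(\mu_{W,L})$, and is bounded on each set of bounded energy. Hence $\mu_{W,L}$ is stationary. Let $P_t$ be the semigroup and let $J$ reverse all velocities. Then
\begin{equation}\label{rev}
P_t^*=JP_tJ,\qquad\|f\|_2^2-\|P_tf\|_2^2=2\int_0^t\md(P_sf)\,ds,
\end{equation}
where, with $f^{ij,\sigma}$ denoting the value of $f$ after the collision,
\[
\md(f):=\frac12\,\mu_{W,L}\Bigl(\sum_{i<j}\gamma(q_i-q_j)\int(w\cdot\sigma)_-(f^{ij,\sigma}-f)^2\,d\sigma\Bigr).
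\]

The next lemma bounds dynamical clusters, in the manner of \cite{Si74, BGSS}. We need it for two evolutions at once. Fix $W'\subseteq W$. Given finite configurations $S'\subseteq S$, let $S$ move alone with the halo $W$, and let $S'$ move alone with the halo $W'$. If there is noise, use the same marks for both.

Two particles are {\it linked} at a given time if, in one of the two evolutions, their relative position is in $K(W)$ or they make a random collision. Their distance at that time is the length of the link. Call $S$ a {\it cluster} if, for some $S'$, the links made during $[0,\tau]$ connect $S$. Call it {\it $D$-long} if, for some $S'$, these links connect $S$ but those of length at most $D$ do not. For any $S'\subseteq S$, each component of the graph of links moves as if it were alone, and so is a cluster.

Let $M(S):=|S|+\beta H(S)$. Let $\nu$ be the measure on finite configurations modulo translations whose $n$-particle part is
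\[
\frac{z^n}{n!}e^{-\beta U}\prod_{i=1}^n\varphi(v_i)\,dq_2\cdots dq_n\,dv_1\cdots dv_n,
\]
multiplied by the law of the marks.

\begin{lmm}\label{cluster}
If $z_0$ is small enough, there is $\tau\in(0,1]$, independent of the halos, the noise and the torus, such that
\[
\nu(e^{M/6};\,S\text{ is a cluster})\le C.
\]
If there is no noise, $D\ge1$, and the bumps with $|c|>D-1$ have size at most $\delta\in(0,1]$, then $\nu(e^{M/6};\,S\text{ is $D$-long})\le C\delta$.
\end{lmm}
\begin{proof}
For a pair $(S,S')$, let $t_*$ be the time at which the links first connect $S$. Let $\tau:=1/(6\lambda)$, with $\lambda\ge1$ to be chosen, and put
\[
Z_N:=\int\sum_{S'\subseteq S}Me^{(1/3-\lambda t_*)M}1_{\{|S|\le N,\,t_*\le\tau\}}\,d\nu.
\]
If $t_*=0$, there is a spanning tree with all edges in $K(W)$. Since $Me^{M/3}\le6e^{M/2}$, this case contributes at most
\[
6\sum_{n\ge1}\frac{z^n}{n!}\,2^nn^{n-2}|K(W)|^{n-1}e^{n/2}2^{nd/2}\le C_0
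\]
when $z_0$ is small.

If $t_*=t>0$, then outside a null set exactly two components merge at time $t$. To see this, suppose that more than two merge, and translate a leaf of a tree that joins them. The time $t$ is determined by the other components, and the translations for which the leaf makes its first link exactly then form a null set.

The two parts move independently before time $t$, and $M=M_1+M_2$. Fix each of them modulo translation. The mean volume of the relative translations for which their first link falls in $dt$ is at most
\[
C\sum|v_i-v_j|\,dt\le CM_1M_2\,dt.
\]
Here the sum is over both evolutions and over $i,j$ in different parts. The first bound uses the bounded area of the spheres and $\int\gamma\le2$. The second holds because the kinetic energy in either evolution is at most $H(S)$, and likewise for each part.

We must therefore integrate $C(M_1+M_2)M_1M_2e^{(1/3-\lambda t)(M_1+M_2)}$ over the two parts, and over times $t$ later than both of their connection times. Since
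\[
\int_{t_*}^\infty Me^{(1/3-\lambda t)M}dt=\lambda^{-1}e^{(1/3-\lambda t_*)M},
\]
this gives $Z_N\le C_0+C_1\lambda^{-1}Z_{N-1}^2$. If $\lambda\ge4C_0C_1$, induction yields $Z_N\le2C_0$. The first claim follows.

For the second, insert the weight $1/\delta$ in $Z_N$ whenever the links of length at most $D$ made by time $t_*$ fail to connect $S$. Let $\Psi(x)$ be $1$ for $|x|\le D$ and $1/\delta$ otherwise. At a merger, the weight is at most the product of the weights of the parts and the value of $\Psi$ at the new link. At time zero it is at most the product of $\Psi$ over any spanning tree. The integrals of $\Psi$ over $K(W)$ and over the spheres are bounded in terms of $d$. So the same proof applies.
\end{proof}

A particle of a cluster moves at most $CM$ during $[0,\tau]$. Combine Lemma \ref{cluster} with the bound on correlation functions. For a Gibbs configuration, a ball $B$ of radius $\rho\ge1$ and any $k\ge1$, we get
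\begin{equation}\label{tails}
\begin{split}
\pp(\text{some cluster with $M>k$ visits $B$})&\le C\rho^de^{-k/7},\\
\pp(\text{some $D$-long cluster visits $B$})&\le C\rho^d\delta.
\end{split}
\end{equation}
These events refer to all finite subsets $S$ of the configuration and all $S'$ at once. We may therefore choose $S'$ in any way that depends on the configuration.

\begin{lmm}\label{change}
For all $T,\eta>0$ there is $\delta>0$ with the following property. Suppose that $W'\subseteq W$ have range less than $L/4$ and $s(W\setminus W')\le\delta$. Then the two stationary motions on the torus, without noise, have a translation invariant coupling whose symmetric difference has density at most $\eta$ at each time in $[0,T]$. The number $\delta$ does not depend on $W$, its range, or $L$.
\end{lmm}
\begin{proof}
Start from the coupling of Lemma \ref{gibbs}(a). Suppose that the symmetric difference has density $p$ at some time, and let $S'$ be the common part. Compare each of the two motions with that of $S'$ under $W'$. The compared motions agree on every component that is contained in $S'$ and in which no pair meets a bump of $W\setminus W'$ in the full evolution.

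By the flux bound, the other components with $M\le k$ carry a density at most $Ck(p+\delta)$ of particles. By Lemma \ref{cluster}, those with $M>k$ carry at most $Ce^{-k/7}$. So for a further time $\tau$ the density of the symmetric difference is at most $Ck(p+\delta)+Ce^{-k/7}$. Iterate $\lceil T/\tau\rceil$ times, choosing the values of $k$ from the last step backwards, and then choose $\delta$.
\end{proof}

To replace random collisions by fixed bumps, we must know that a bump will not be used twice. We use the monotone quadratic form of dispersing billiards \cite{SC}.

\begin{lmm}\label{twice}
In a stationary noisy system the following holds almost surely. If $i$ and $j$ make a random collision at time $t$, then
\[
q_k(s)-q_l(s)\ne q_i(t)-q_j(t)\quad\text{whenever }(k,l,s)\ne(i,j,t).
\]
The same holds for two independent copies of the system, with each of the two pairs taken from either copy.
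\end{lmm}
\begin{proof}
Regard two copies as one system in which some pairs do not interact. Let $N$ be the number of particles. The state just after any given random collision has an absolutely continuous law. This settles the case $s=t$. By time reversal it remains to treat $s>t$, and we put $t=0$.

Fix $q(0)$. The path up to time $s$ is determined by $v(0+)$ and by the pairs, times $t_a$ and normals $\sigma_a$ of the random collisions in $(0,s)$. These continuous parameters have an absolutely continuous law. Outside a null set, they lie in one of countably many open sets on which the order of events is constant and each free flight depends smoothly on them.

We claim that $q(s)$ is a submersion in the parameters. The equation in the lemma then confines the parameters and $s$ to countably many submanifolds of codimension $d\ge2$. Their projections to the parameter space are null, which proves the lemma.

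Consider the variations of the parameters that fix the relative position of the colliding pair at each random collision. Each collision adds $d$ parameters and $d$ constraints, so these variations form a space of dimension at least $dN$. It is enough to show that $\delta q(s)=0$ forces such a variation to vanish.

Let $Q:=\sum_i\delta q_i\cdot\delta v_i$. Then $Q(0)=0$, and $Q'=|\delta v|^2$ in free flight. At an event at time $t'$, let
\[
\Delta:=\delta q^-+v^-\delta t'=\delta q^++v^+\delta t'.
\]
The jump of the kinetic energy is locally constant, so $v^+\cdot\delta v^+=v^-\cdot\delta v^-$. Hence
\[
Q^+-Q^-=\Delta\cdot\delta(v^+-v^-).
\]
At a random collision the two particles have the same $\Delta$ and receive opposite impulses, so this is zero.

At an impact, $v^+-v^-=\lambda\nabla\psi(q)$, where $\psi(q)=|q_i-q_j-c|$ for the pair and sphere involved. The potential is higher inside the sphere. So the impulse points outward, whether the pair enters, leaves or is reflected, and $\lambda>0$. Since $\Delta\cdot\nabla\psi=0$ and $\psi$ is convex, $Q^+-Q^-=\lambda\,\Delta\cdot\nabla^2\psi\,\Delta\ge0$.

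Thus $\delta q(s)=0$ implies $\delta v=0$ on $(0,s)$. Going through the events in order, we find that $\delta q$ remains zero. At a random collision the constraint gives $\delta t_a=0$, and then $\delta v^\pm=0$ gives $\delta\sigma_a=0$ because $w\cdot\sigma_a\ne0$. This proves the claim.
\end{proof}

A {\it cylinder function} has the form $F(\sum_ig_1(q_i,v_i),\ldots,\sum_ig_p(q_i,v_i))$, where the $g_j$ are smooth and compactly supported, and $F$ is smooth with $|F|\le1$. Fix a countable family $\mc$ of these that is dense, in $L^2$ of every Gibbs measure, among the functions bounded by one. For a stationary process $X$ and $A_i\in\mc$, we call $\ee\prod_iA_i(X_{t_i})$ a {\it correlation}.

For $0<a<1$, let $W(\ell,\theta,a)$ be the random halo with bumps $(c,a,\log(1/a))$, where the centers $c$ form a Poisson process in $\ma_\ell$ of intensity $\theta a^{1-d}/(2|\ma_\ell|)$. As $a\to0$, its size tends to $\theta/2$ and its integral tends to zero, in probability.

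\begin{lmm}\label{bg}
Fix a noisy system, whose halo $W$ need not be admissible. Add independent halos $W(\ell,\theta,a)$ and $W(\ell',\theta',a')$ to $W$, and remove the noise. As $(a,a')\to(0,0)$, each correlation of the resulting system on the torus converges in probability to that of the noisy system. The convergence is uniform over bounded times and compact sets of $(z,\beta)$.
\end{lmm}
\begin{proof}
We follow Gallavotti \cite{Ga}. Fix $T$ and an initial state outside a null set. A noisy path on $[0,T]$ is described by the pair, the kind and the variables $(t_b,\sigma_b)$ of each random collision. Its density is the product of the rates of these collisions, times $e^{-\Lambda}$, where $\Lambda$ is the time integral of the total rate.

Given such a path, let $x_b$ be the relative position at the $b$th collision. Place a ball of radius $a$ with center $x_b-a\sigma_b$, together with its reflection in the origin. Use $a'$ for a collision of the second kind. For small radii the heights exceed the total energy, so these balls reflect. By Lemma \ref{twice}, for almost every path they are touched only at the prescribed collisions, once the radii are small enough.

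The deterministic motion therefore follows the given path exactly, provided that no other new ball meets the path of a relative position. These paths are piecewise linear, and $\int(w\cdot\sigma)_-d\sigma$ is $|w|$ times the volume of the unit ball in $\rr^{d-1}$. Bounding the volume of the tubes around the paths shows that this condition has probability at least $e^{-\Lambda-o(1)}$.

The map from the variables $(t_b,\sigma_b)$ to the centers is triangular, with Jacobian factors $a^{d-1}(w\cdot\sigma_b)_-$. Either a center or its negative may be the Poisson point. So the Poisson formula shows that the law of the deterministic path, averaged over the new bumps, dominates a measure whose density has lower limit at least the noisy density. The noisy density has total mass one. By Fatou's lemma, the laws converge in total variation.

The same argument applies to two copies that share the new bumps, and their limit consists of two independent noisy systems. Hence the first and second moments of a correlation, computed with initial law $\mu_{W,L}$, converge to its noisy value and the square of that value. The new Gibbs measure differs from $\mu_{W,L}$ by $o(1)$ in total variation, because the volume of the new bumps tends to zero.

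Finally, the flux bound gives $\ee|A(X_t)-A(X_0)|\le C_A|t|$ for $A\in\mc$ and halos of bounded size, with or without noise. Also $\mu_{W,L}$ is continuous in total variation as a function of $(z,\beta)$. Uniformity follows by using finite nets.
\end{proof}

The last three lemmas concern noisy systems, and norms are taken with respect to $\mu_{W,L}$. Let $\Pi$ denote averaging over all velocities, and let $\Pi_\rho$ denote averaging over the velocities of the particles outside $B_\rho$. Say that $f$ is a {\it $(\rho_0,T)$-forecast} if $f=\ee(G\mid X_0)$, where $|G|\le1$ and $G$ is determined by the configuration in $B_{\rho_0}$ during $[0,T]$.

\begin{lmm}\label{far}
Given $D,\rho_0,T,\eta>0$, there are $\rho$ and $\ell_0$ such that the following holds. In every noisy system with $\ell\ge\ell_0$ whose halo has range at most $D$, every $(\rho_0,T)$-forecast satisfies $\|f-\Pi_\rho f\|_1\le\eta$.
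\end{lmm}
\begin{proof}
Let $X$ and $X'$ be two versions of the process with the same labels and marks, whose initial laws have densities at most $2$. Call a particle {\it bad} at a given time if its states in $X$ and $X'$ differ. Let $p_s(y)$ be the probability that the unit ball about $y$ contains a bad particle at time $s$, in either version. Let $p_s^*(y)$ be the probability that this happens at some time in $[s,s+\tau]$. Put
\[
\kappa_r:=1_{B_r}+\ell^{-d}1_{B_{r\ell}}+(\ell')^{-d}1_{B_{r\ell'}}.
\]
We claim that for each $k\ge1$ there is $r$, independent of $\ell$, $\ell'$ and $L$, such that
\begin{equation}\label{rec}
p_s^*\le Ck^de^{-k/7}+C_{k,D}\,\kappa_r*p_s.
\end{equation}

Let $S'$ consist of the particles that are not bad at time $s$, and form the links for $(X_s,S')$ and for $(X'_s,S')$. Both versions still have densities at most $2$. By \eqref{tails}, except with probability $Ck^de^{-k/7}$, every component that comes within distance $Ck$ of $y$ has $M\le k$. A particle whose two components lie in $S'$ follows the motion of $S'$ in both versions.

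So, outside the exceptional event, a bad visitor to the unit ball about $y$ gives a chain of at most $k$ distinct particles of $X_s$ or of $X_s'$. It starts within $Ck$ of $y$ and ends at a bad particle. Each consecutive pair is of one of three types:
\begin{enumerate}
\item[(i)] Its distance is at most $D+Ck$.
\item[(ii)] Its distance is at most $2\ell+Ck$, and it has a mark of the first kind in $[s,s+\tau]$ with $u\le Ck$.
\item[(iii)] The same holds with $\ell'$ and a mark of the second kind.
\end{enumerate}

The marks are independent of $(X_s,X'_s)$ and of each other. A given pair has a mark as in (ii) with probability at most $Ck\ell^{-d}$, and a particle has at most $C_k\ell^d$ possible partners. The same holds for (iii). Thus summing over one step of a chain costs a bounded factor.

If all steps have type (i), the chain ends within a bounded distance of $y$. Otherwise, single out a step of the highest type present, and sum over the other steps from the two ends. For type (ii) this gives at most $C_{k,D}\ell^{-d}$ for each bad particle within $C_{k,D}\ell$ of $y$, and similarly for type (iii). This proves \eqref{rec}.

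Now $\int\kappa_r\le Cr^d$ and $\kappa_r*\kappa_{r'}\le C_{r,r'}\kappa_{r+r'}$. Iterate \eqref{rec}, choosing the values of $k$ from the last step backwards. We obtain $r\ge1$ and $C'$, independent of $\ell$, $\ell'$ and $L$, such that
\[
\pp(G(X)\ne G(X'))\le\eta/8+C'(\kappa_r*p_0)(0).
\]
Let $\rho:=r+1$. Suppose that $X_0$ and $X_0'$ differ only in velocities outside $B_\rho$. Then
\[
(\kappa_r*p_0)(0)\le C\,\ee\sum_ic_i1_{\{v_i\ne v_i'\}},
\]
where $c_i:=\ell^{-d}1_{\{|q_i|\le2r\ell\}}+(\ell')^{-d}1_{\{|q_i|\le2r\ell'\}}$. Note that $\sum c_i^2\le Cr^d\ell^{-d}$.

Let $E:=\{f>\Pi_\rho f\}$. Give $X_0$ the Gibbs law, and give $X_0'$ the density $1+1_E-\Pi_\rho1_E$. The positions and the velocities in $B_\rho$ have the same law in both. Condition on them. The other velocities of $X_0$ are independent, and those of $X_0'$ have relative entropy at most $\log2$ with respect to them.

Marton's inequality \cite{Ma}, \cite[Section 8.1]{BLM} states that a product measure and a measure of relative entropy $h$ have a coupling with $\sum_i\pp(v_i\ne v_i')^2\le h/2$. With this coupling,
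\[
\|f-\Pi_\rho f\|_1=2\bigl(\ee G(X')-\ee G(X)\bigr)\le\eta/2+CC'r^{d/2}\ell^{-d/2}.
\]
This is at most $\eta$ for large $\ell$.
\end{proof}

\begin{lmm}\label{poinc}
In every noisy system, if $|f|\le1$, $\rho\ge1$ and $\ell>4\rho$, then
\[
\|\Pi_\rho f-\Pi f\|_2^2\le C\theta^{-1}\md(f)+C\rho^d\ell^{-d/2}.
\]
\end{lmm}
\begin{proof}
We may assume that $\ell$ is large. Let $B$ be a ball of radius $\ell/4$ centered at distance $3\ell/2$ from the origin, and let $N$ be the number of particles in it. When $N=k$, our choice of $s_0$ leaves a volume of at least $|B|/2-Ck$ in which a new particle has zero interaction. By \eqref{gnz},
\[
\pp(N=k+1)\ge\frac{z(|B|/2-Ck)}{k+1}\,\pp(N=k).
\]
The factor is at least $2$ for $k\le2c\ell^d$. So $N\ge c\ell^d$ except with exponentially small probability. Condition on positions for which this holds.

Let $F:=\Pi_\rho f$. For a particle $j$ in $B$, let $F+h_j$ be the conditional expectation of $f$ given $v_j$ and the velocities in $B_\rho$. The $h_j$ are orthogonal, $|h_j|\le2$ and $\sum_j\|h_j\|_2^2\le1$. For $i$ in $B_\rho$ we have $q_i-q_j\in\ma_\ell$. Put
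\[
\md_{ij}(f):=\ee\int(w\cdot\sigma)_-(f^{ij,\sigma}-f)^2\,d\sigma.
\]
Jensen's inequality gives
\begin{equation}\label{jensen}
\md_{ij}(f)\ge\md_{ij}(F+h_j)\ge\tfrac12\md_{ij}(F)-C\|h_j\|_2.
\end{equation}

The function $F$ does not depend on $v_j$, and the collision replaces $v_i\cdot\sigma$ by the independent Gaussian $v_j\cdot\sigma$. For independent copies $\xi,\xi'$ of a real Gaussian and any function $\psi$,
\[
\ee\bigl(|\xi-\xi'|(\psi(\xi)-\psi(\xi'))^2\bigr)\ge c\,\mathrm{Var}\,\psi(\xi).
\]
Indeed, one can compare both values with the value at a third copy, which is at a fixed positive distance from both with probability at least $1/2$. Apply this to the directions $\sigma$ of an orthonormal basis, use the Efron--Stein inequality, and average over bases. This shows that $\md_{ij}(F)\ge c\,\ee\,\mathrm{Var}_{v_i}F$.

Now multiply \eqref{jensen} by $|\ma_\ell|^{-1}$ and sum over $i$ and $j$. Since $\sum_j\|h_j\|_2\le C\ell^{d/2}$, the total error is at most $C\rho^d\ell^{-d/2}$. The Efron--Stein inequality gives $\mathrm{Var}\,F\le\sum_i\ee\,\mathrm{Var}_{v_i}F$. Averaging over the positions completes the proof.
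\end{proof}

The next lemma says that a forecast for the distant future hardly depends on the exact time. The halo enters only through its range.

\begin{lmm}\label{shift}
Given $D,\rho_0,T,\eta>0$, there is $\ell_0$ such that the following holds. In every noisy system with $\ell\ge\ell_0$ whose halo has range at most $D$, every $(\rho_0,T)$-forecast $f$ satisfies, for $0<s\le u\le T$,
\begin{align}
\frac1u\int_0^{2u}\|P_tf-\Pi P_tf\|_2^2\,dt&\le\frac{C}{\theta u}+\eta,\label{flat}\\
\|P_{u+s}f-P_uf\|_2^2&\le C\Bigl(\frac1{\theta u}+\frac su+\eta\Bigr).\label{kt}
\end{align}
Here $C$ depends only on $d$, $z$ and $\beta$.
\end{lmm}
\begin{proof}
For $t\le2u$, the function $f_t:=P_tf$ is a $(\rho_0,3T)$-forecast. By Lemmas \ref{far} and \ref{poinc}, if $\ell_0$ is large then
\[
\|f_t-\Pi f_t\|_2^2\le C\theta^{-1}\md(f_t)+\eta/2.
\]
By \eqref{rev}, $\int_0^\infty\md(f_t)\,dt\le1/2$. This proves \eqref{flat}.

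Let $h:=s/2$. By \eqref{rev}, $Jf_{t+s}=P_h^*Jf_{t+h}$. Since $J$ is an isometry and $J\Pi=\Pi$,
\begin{align*}
\|f_{t+s}-f_t\|_2&=\|P_h^*Jf_{t+h}-Jf_t\|_2\\
&\le2\|f_{t+h}-\Pi f_{t+h}\|_2+\|P_h^*P_hf_t-f_t\|_2+2\|f_t-\Pi f_t\|_2.
\end{align*}
Since $P_h$ is a contraction, the square of the middle term is at most $\|f_t\|_2^2-\|f_{t+h}\|_2^2$. The integral of this over $[0,u]$ is at most $h$. The left side is non-increasing in $t$. Squaring, averaging over $t\in[0,u]$ and using \eqref{flat} gives \eqref{kt}.
\end{proof}

\section{Proof of Theorem \ref{dyn} (Infinite Dynamics)}\label{dynproof}
Uniqueness of the Gibbs measure is in Lemma \ref{gibbs}. Consider a tight family of halos, and fix $\rho$ and $\eta$. By \eqref{tails}, we can choose $k$ and $D$ so that, with probability at least $1-\eta$, every cluster that visits $B_\rho$ has $M\le k$ and is not $D$-long. Such a cluster stays in a ball $B_{\rho'}$, where $\rho'$ is the same for the whole family.

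On this event, take any finite $S$ with $\omega\cap B_{\rho'}\subseteq S\subseteq\omega$, and let $S':=\omega\cap B_{\rho'}$. Each component that visits $B_\rho$ lies in $S'$. So $S$ and $S'$ have the same motion in $B_\rho$ during $[0,\tau]$. Negative times follow by reversal. Since $\eta$ is arbitrary, this constructs $\Phi_t$ for $|t|\le\tau$.

The same comparison holds on a torus. A second use of \eqref{tails} shows that $S'$ stays in a fixed larger ball with probability at least $1-\eta$. For large $L$, its motions on the torus and in $\rr^d$ then coincide.

Given $t_1,\ldots,t_p\in[-\tau,\tau]$, put $\rho_p:=\rho$ and $\rho_{i-1}:=\rho_i'$. Define the {\it pruned motion} as follows. Start with $\omega\cap B_{\rho_0}$, run it in $\rr^d$ for time $t_1$, delete the particles outside $B_{\rho_1}$, run for time $t_2$, and so on. On a large torus, stationarity shows that the pruned motion and the true motion agree in $B_\rho$ with probability at least $1-2p\eta$.

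Let finite halos $W_j$ increase to $W$, and take tori with sides $L_j\to\infty$ larger than four times their ranges. By Lemma \ref{gibbs}, $\mu_{W_j,L_j}\to\mu_W$ in total variation on $B_{\rho_0}$. For almost every initial configuration, the pruned motions for $W_j$ and $W$ coincide when $j$ is large. Taking $p=1$ and $\eta\to0$ shows that $\Phi_t$ preserves $\mu_W$.

The estimate for the pruned motion therefore holds in $\rr^d$ as well. The identity $\Phi_s\Phi_t=\Phi_{s+t}$ for $|s|,|t|,|s+t|\le\tau$ holds on tori, so it passes to the limit. Iteration defines the flow, and the theorem is proved.

The pruned motion depends only on the configuration in $B_{\rho_0}$. With Lemma \ref{gibbs}, the proof also gives the following.

\begin{lmm}\label{approx}
The difference between a correlation on the torus and in $\rr^d$ tends to zero as $L\to\infty$. This is uniform over bounded times, compact sets of $(z,\beta)$ and halos with a common bound on the range. If finite halos $W_j$ increase to $W$, their correlations in $\rr^d$ converge to those of $W$.
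\end{lmm}

\section{Proof of Theorem \ref{main} (Mixing)}\label{mainproof}

\subsection{Construction of the Halo}
The order in which the parameters are chosen is important. We choose first all the collision rates, then the ranges, then the tori, and last the radii.

We will have $\theta_1\le\min\{\ep,s_0\}/2$ and $\theta_{n+1}\le\theta_n/2$. Put $T_n:=n/\theta_n$. An {\it $n$-test} is a correlation with at most $n$ factors, taken from the first $n$ elements of $\mc$, with times in $[0,2T_{n+1}]$, with $z_0/n\le z\le z_0$ and with $1/n\le\beta\le n$.

First, given $\theta_{n+1}$, choose $\theta_{n+2}$ so small that removing bumps of size at most $2\theta_{n+2}$ from an admissible halo changes each $n$-test in $\rr^d$ by at most $1/n$. Lemmas \ref{change} and \ref{approx} allow this with no information about ranges.

Second, put $\ell_0:=3+1/\ep$. Choose $\ell_n\ge3\ell_{n-1}$ so large that Lemma \ref{shift} applies with $D=3\ell_{n-1}$, $T=T_{n+1}$ and $\eta=1/n$, for the parameters $(z,\beta)$ of $n$-tests. Take for $\rho_0$ the radius of a ball on which the first $n$ elements of $\mc$ depend.

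Third, use Lemma \ref{approx} to choose $L_n\ge10\ell_{n+1}$. We require that, for every admissible halo of range at most $2\ell_{n+1}+1$, each $n$-test on the torus of side $L_n$ is within $1/n$ of its value in $\rr^d$.

Fourth, let $W_n:=W(\ell_n,\theta_n,a_n)$ be independent. Write $W_{<n}$ and $W_{\le n}$ for the corresponding unions. The {\it $n$th noisy system} has the halo $W_{<n}$, the noise parameters $(\theta_n,\ell_n)$ and $(\theta_{n+1},\ell_{n+1})$, and the side $L_n$.

Suppose that $a_1,\ldots,a_{n-1}$ have been fixed. Apply Lemma \ref{bg} conditionally on $W_{<n}$, and use bounded convergence. We get $\alpha_n\in(0,1)$ such that, if $a_n,a_{n+1}\le\alpha_n$, the following hold with probability at least $1-2^{-n-1}$:
\begin{itemize}
\item $s(W_n)\le\theta_n$ and $\int gW_n\le2^{-n}\ep$.
\item Each $n$-test for $W_{\le n+1}$ on the torus of side $L_n$ is within $1/n$ of its value in the $n$th noisy system.
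\end{itemize}
Take $a_n:=\min\{\alpha_1,\ldots,\alpha_n\}$. With positive probability these statements hold for all $n$. Fix such a realization and let $W:=\bigcup_nW_n$.

This is an admissible halo with the three smallness properties in the theorem. Pass from $W$ to $W_{\le n+1}$, then to the torus, and then to the noisy system. We find that every $n$-test $\Gamma$ satisfies
\begin{equation}\label{window}
|\Gamma(\text{infinite gas with halo }W)-\Gamma(n\text{th noisy system})|\le3/n.
\end{equation}

From now on fix $z$ and $\beta$. Write $\mu:=\mu_W$, and let $\mu_n$ be the Gibbs measure of the $n$th noisy system. By Lemma \ref{gibbs}, $\mu_n\to\mu$ in total variation on each ball.

\subsection{Ergodicity}
Take $A\in\mc$, and in the $n$th noisy system let
\[
f_n:=\frac1{T_n}\int_0^{T_n}P_tA\,dt.
\]
Along a subsequence, $\mu_n(f_nY)\to\mu(fY)$ for all bounded local $Y$, where $|f|\le1$. We have $\mu(f)=\mu(A)$. By \eqref{window} and the mean ergodic theorem, $\mu(fA)$ is the squared norm of the projection of $A$ onto the invariant functions. So ergodicity will follow if $f$ is constant.

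Since $\theta_nT_n=n$, the bound \eqref{flat} shows that $f$ depends only on the positions. We show next that it is locally constant in each of them. Fast particles are used for this, because the bumps hardly deflect them.

Let $O$ be a ball and $\xi\in C_c^\infty(O)$. Let $\psi$ be a bounded smooth function of finitely many sums $\sum_ig_j(q_i)$, with $g_j\in C_c^\infty(\rr^d)$, which vanishes unless all particles are at distance more than $1$ from $\overline O$. Given a unit vector $e$, choose $\chi\in C_c^\infty(\rr^d)$ with $\int\chi(v)v\,dv=e$. Let $U_m(x|\omega):=\sum_{q\in\omega}W_{\le m}(x-q)$. For $\lambda\ge1$, define the bounded local function
\[
Y:=\sum_i\xi(q_i)\,\psi(\omega\setminus i)\,\chi(v_i/\lambda)\,\varphi(v_i)^{-1}e^{\beta U_m(q_i|\omega\setminus i)}.
\]

Let $\dot Y$ be its derivative in free flight, and let $I_n$ be the mean sum of the absolute values of its jumps per unit time in the $n$th noisy system. By stationarity,
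\[
\bigl|\ee\bigl(f_n(X_t)(Y(X_t)-Y(X_0))\bigr)\bigr|=|\mu_n(Y(f_n-P_tf_n))|\le2t\|Y\|_\infty/T_n.
\]
Dividing by $t$ and letting $t\to0$ gives
\begin{equation}\label{ydot}
|\mu_n(f_n\dot Y)|\le2\|Y\|_\infty/T_n+I_n.
\end{equation}

We estimate $I_n$ for $n>m$. The $i$th term of $Y$ vanishes when $i$ is in hard core contact. So it jumps only when $i$ has an impact at a bump, or a random collision, with some particle $j$. The Gibbs density has the same value just before and just after. By \eqref{gnz}, applied to $i$ and $j$, the product of this density and the $i$th term is
\[
\chi(v_i/\lambda)\varphi(v_j)
\]
times a bounded factor supported on $\{q_i\in O\}$. The bound on this factor does not depend on $m$, and the factor does not jump at a sphere of $W_{\le m}$.

At such a sphere, with normal $\sigma$, conservation of energy shows that the impulse $p$ satisfies $|p|\le C_m$ and $|p|\,|w\cdot\sigma|\le C_m$. These constants may depend on $W_{\le m}$. Hence the jump of $\chi(v_i/\lambda)\varphi(v_j)$, multiplied by the flux factor $|w\cdot\sigma|$, has integral at most $C_m\lambda^d$ over the two velocities.

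At the other spheres and at random collisions, bound the jump by the sum of the absolute values before and after. The later bumps have size at most $\theta_m$, and $\theta_n+\theta_{n+1}\le\theta_m$. Altogether, with constants that also depend on $\xi$, $\psi$ and $\chi$,
\[
I_n\le C_m\lambda^d+C\theta_m\lambda^{d+1}.
\]

Let $n\to\infty$ in \eqref{ydot}. This is allowed because $\dot Y$ is local and grows at most linearly in the velocities. The terms in which the derivative falls on $\psi$ have mean zero against $f$, since they are linear in the other velocities. By \eqref{gnz} we obtain
\[
z\Bigl|\mu\Bigl(\psi(\omega)\int f(\omega\cup x)\,e\cdot\nabla\xi(x)\,e^{-\beta(U-U_m)(x|\omega)}dx\Bigr)\Bigr|\le\frac{C_m}{\lambda}+C\theta_m.
\]
Let $\lambda\to\infty$ and then $m\to\infty$. The halo has finite volume, so $U(x|\omega)$ is a finite sum for almost every $x$ outside the hard cores, and $U-U_m\to0$ there. Thus, for almost every $\omega$, the function $x\mapsto f(\omega\cup x)$ has zero distributional gradient outside the hard cores.

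Given the particles outside $B_R$ and the number inside, the law of the positions inside is equivalent to Lebesgue measure on the open set allowed by the hard cores. So $f$ is almost everywhere constant on each component of that set.

We now show that one particle can be carried between any two allowed places $x,y\in B_b$, with all others returning to where they were. Join two points of $\omega$ if their distance is at most $2$. We may assume that $z_0|B_2|\le1/2$. Counting paths and applying the Borel--Cantelli lemma shows that, for all large integers $R$, each resulting component that meets $B_R$ has diameter at most $\sqrt R$. Choose a point in each component, and let $\bar q$ be the point chosen for the component of $q$.

Let $\pi$ be the nearest point projection onto $\overline{B}_{b+2}$. Let $\zeta$ be a Lipschitz cutoff, with values in $[0,1]$, that is $1$ on $B_{1/4}$ and $0$ outside $B_{1/2}$. For $0\le t\le2$, move the points of $\omega\cap B_R$ by
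\[
q\mapsto q+t\,\zeta(\bar q/R)\,\pi(q),
\]
and move the extra particle by $x\mapsto(1+t)x$. For large $R$, all moving points stay in $B_R$.

Since $\pi$ is monotone, the distance between points with the same value of $\zeta$ never falls below its initial value. Points with different values are at a distance $r>2$, which remains at least $r-C_b(r+\sqrt R)/R>1$. So the motion respects the hard cores.

At $t=2$, the points in $B_{3b+6}$ are more than $3$ apart. The extra particle can then travel from $3x$ to $3y$, going around the others one at a time. Finally, reverse the deformation. We conclude that $f(\omega\cup x)=\tilde f(\omega)$ for almost every allowed $x$, for some function $\tilde f$.

Let $F$ be a bounded local function. Then $F(\omega\cup x)=F(\omega)$ for $x$ outside a bounded set. By \eqref{gnz} and the hard core bound,
\[
\limsup_{R\to\infty}\mu\Bigl(|\tilde f-F|\,\frac1{|B_R|}\int_{B_R}e^{-\beta U(x|\omega)}dx\Bigr)\le C\mu(|f-F|).
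\]
By the spatial ergodic theorem, the average on the left tends to a positive constant. Letting $F$ approach $f$ gives $\tilde f=f$. Thus $f$ is unchanged when finitely many particles are added or removed. By tail triviality it is constant. Hence $\Phi_t$ is ergodic.

\subsection{Mixing of All Orders}
We use induction on the number $k+1$ of factors, the case of one factor being trivial. By approximation, it suffices at each step to take $A_i\in\mc$.

Consider a sequence of times $0=t_0<\cdots<t_k$ whose gaps all tend to infinity. Passing to a subsequence, we may assume that the largest gap is $u=t_{m+1}-t_m$ for a fixed $m$. Put
\[
F:=\prod_{i\le m}A_i\circ\Phi_{t_i},\qquad G:=\prod_{i>m}A_i\circ\Phi_{t_i}.
\]
Let $n$ be determined by $T_n\le t_k<T_{n+1}$. Then $n\to\infty$ and $\theta_nu\ge n/k$.

In the $n$th noisy system, let
\[
f:=\ee\Bigl(\prod_{i>m}A_i(X_{t_i-t_{m+1}})\Bigm|X_0\Bigr).
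\]
For large $n$, Lemma \ref{shift} applies to this forecast. Fix $s>0$. By the Markov property, adding $s$ to $t_{m+1},\ldots,t_k$ changes the noisy correlation by at most $\|P_{u+s}f-P_uf\|_2$. This tends to zero by \eqref{kt}. Both correlations are $n$-tests when $n$ is large. So \eqref{window} gives
\[
\mu(F\cdot G\circ\Phi_s)-\mu(FG)\to0\quad\text{for every }s>0.
\]

Average over $s\in[0,S]$ and apply the Cauchy--Schwarz inequality. The induction hypothesis applies to the bounded functions $A_i\cdot A_i\circ\Phi_{s-s'}$ with $i>m$. It gives
\begin{align*}
&\limsup|\mu(FG)-\mu(F)\mu(G)|^2\le\limsup\mathrm{Var}_\mu\Bigl(\frac1S\int_0^SG\circ\Phi_s\,ds\Bigr)\\
&\qquad=\frac1{S^2}\int_0^S\!\!\int_0^S\prod_{i>m}\mu(A_i\cdot A_i\circ\Phi_{s-s'})\,ds\,ds'-\prod_{i>m}\mu(A_i)^2.
\end{align*}

If $G$ has one factor, the right side tends to zero as $S\to\infty$ by ergodicity. Otherwise $k\ge2$, and it tends to zero by the case of two factors, which has already been proved. Finally, the induction hypothesis gives $\mu(F)\mu(G)\to\prod_i\mu(A_i)$. This completes the proof of Theorem \ref{main}.

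\begin{thebibliography}{99}
\bibitem{AGL} M. Aizenman, S. Goldstein and J. L. Lebowitz, Ergodic properties of an infinite one dimensional hard rod system. {\it Comm. Math. Phys.} {\bf 39} (1975).
\bibitem{Al} R. Alexander, Time evolution for infinitely many hard spheres. {\it Comm. Math. Phys.} {\bf 49} (1976).
\bibitem{AK} D. V. Anosov and A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms. {\it Trans. Moscow Math. Soc.} {\bf 23} (1970).
\bibitem{BGST} P. B\'alint, T. Gilbert, D. Sz\'asz and I. P. T\'oth, What mathematical billiards teach us about statistical physics? arXiv:2009.06284.
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, Cluster expansion for a dilute hard sphere gas dynamics. arXiv:2205.04110.
\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, {\it Concentration Inequalities}. Oxford University Press, 2013.
\bibitem{CFS} I. P. Cornfeld, S. V. Fomin and Ya. G. Sinai, {\it Ergodic Theory}. Springer, 1982.
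\bibitem{DHM} Y. Deng, Z. Hani and X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics. arXiv:2408.07818.
\bibitem{FFG} P. A. Ferrari, R. Fern\'andez and N. L. Garcia, Perfect simulation for interacting point processes, loss networks and Ising models. {\it Stochastic Process. Appl.} {\bf 102} (2002).
\bibitem{FFL} J. Fritz, T. Funaki and J. L. Lebowitz, Stationary states of random Hamiltonian systems. {\it Probab. Theory Related Fields} {\bf 99} (1994).
\bibitem{Ga} G. Gallavotti, Rigorous theory of the Boltzmann equation in the Lorentz gas. Nota interna 358, Istituto di Fisica, Universit\`a di Roma, 1972.
\bibitem{GL} S. Goldstein and J. L. Lebowitz, Ergodic properties of an infinite system of particles moving independently in a periodic field. {\it Comm. Math. Phys.} {\bf 37} (1974).
\bibitem{KT} Y. Katznelson and L. Tzafriri, On power bounded operators. {\it J. Funct. Anal.} {\bf 68} (1986).
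\bibitem{La} O. E. Lanford, Time evolution of large classical systems. {\it Lecture Notes in Physics} {\bf 38}, Springer, 1975.
\bibitem{LL} O. E. Lanford and J. L. Lebowitz, Time evolution and ergodic properties of harmonic systems. {\it Lecture Notes in Physics} {\bf 38}, Springer, 1975.
\bibitem{LP} J. L. Lebowitz and O. Penrose, Modern ergodic theory. {\it Physics Today} {\bf 26} (1973).
\bibitem{LO} C. Liverani and S. Olla, Ergodicity in infinite Hamiltonian systems with conservative noise. {\it Probab. Theory Related Fields} {\bf 106} (1996).
\bibitem{Ma} K. Marton, A simple proof of the blowing-up lemma. {\it IEEE Trans. Inform. Theory} {\bf 32} (1986).
\bibitem{OVY} S. Olla, S. R. S. Varadhan and H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise. {\it Comm. Math. Phys.} {\bf 155} (1993).
\bibitem{Ru} D. Ruelle, {\it Statistical Mechanics: Rigorous Results}. Benjamin, 1969.
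\bibitem{Sim} N. Sim\'anyi, Singularities and non-hyperbolic manifolds do not coincide. {\it Nonlinearity} {\bf 26} (2013).
\bibitem{Si72} Ya. G. Sinai, Ergodic properties of a gas of one-dimensional hard rods with an infinite number of degrees of freedom. {\it Funct. Anal. Appl.} {\bf 6} (1972).
\bibitem{Si74} Ya. G. Sinai, Construction of a cluster dynamic for the dynamical systems of statistical mechanics. {\it Vestnik Moskov. Univ. Ser. I Mat. Mekh.} {\bf 29} (1974).
\bibitem{SC} Ya. G. Sinai and N. I. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls. {\it Russian Math. Surveys} {\bf 42} (1987).
\bibitem{VS} K. L. Volkovysskii and Ya. G. Sinai, Ergodic properties of an ideal gas with an infinite number of degrees of freedom. {\it Funct. Anal. Appl.} {\bf 5} (1971).
\end{thebibliography}

\end{document}
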